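\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\T}{\mathbf{T}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\Ob}{\overline{\Omega}}

\begin{document}

\title{The Gleason problem on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Gleason problem for $A(\Omega)$ and $H^\infty(\Omega)$ on every smoothly bounded pseudoconvex domain in $\C^2$, including those on which uniform estimates for $\db$ fail. We also solve it on every bounded pseudoconvex domain in $\C^n$ with real-analytic boundary. In both cases the solution is given by bounded linear operators.
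\end{abstract}
\maketitle

\section{Introduction}

Division problems for bounded holomorphic functions were among the first applications of uniform estimates for the $\db$-equation. For a bounded domain $\Omega\subset\C^n$, let $H^\infty(\Omega)$ be the algebra of bounded holomorphic functions, and let $A(\Omega)=H^\infty(\Omega)\cap C(\Ob)$. This paper concerns the following question, which Gleason \cite{G} asked for the ball algebra in 1964.

\medskip

{\bf The Gleason problem.} Let $p\in\Omega$. Is the ideal of functions vanishing at $p$, in $A(\Omega)$ or in $H^\infty(\Omega)$, generated by $z_1-p_1,\dots,z_n-p_n$?

\medskip

Leibenzon gave an affirmative answer on convex domains with $C^2$ boundary (cf. \cite{H}). Strictly pseudoconvex domains were treated by Henkin \cite{H}, Kerzman--Nagel \cite{KN} and {\O}vrelid \cite{Ov}. For weakly pseudoconvex domains in $\C^2$, Beatrous \cite{B} solved the problem when a complex line through $p$ meets the boundary only at strictly pseudoconvex points. Forn{\ae}ss--{\O}vrelid \cite{FO} solved it for real-analytic boundaries in $\C^2$, and Noell \cite{N} for boundaries of finite type in $\C^2$. Lemmers--Wiegerinck \cite{LW1,LW2} treated classes of Reinhardt domains in $\C^2$ and linearly convex domains with $C^{1+\epsilon}$ boundary. For functions smooth up to the boundary, see Ortega \cite{Or}.

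\medskip

Without boundary regularity the answer can be negative, as Backlund--F\"allstr\"om showed \cite{BF}. To our knowledge, the problem has remained open for general smoothly bounded pseudoconvex domains in $\C^2$, and for real-analytic ones in $\C^n$, $n\ge3$. The standard argument, which combines the Koszul complex with uniform estimates for $\db$, is not available there. Such estimates fail on some smoothly bounded pseudoconvex domains in $\C^3$ and $\C^2$ \cite{S,FS}, and according to a recent preprint of Du \cite{Du} they can fail even on domains of finite type.

\medskip

One step of our proof resembles the idea behind Yuan's solution \cite{Y} of Kerzman's problem on product domains, which builds on \cite{DPZ}. If a kernel vanishes on the boundary, then integration by parts produces no boundary term, so a formula containing many derivatives of the data may still make sense for data that are only bounded. We work with integrals of high derivatives of $f$ along the inner normals. Integration by parts shows that, up to regular terms, such an operator depends only on a rational symbol, and that $\db$ acts on the symbol alone. The Gleason problem is thereby reduced to an equation for symbols. This equation does not involve $f$ and has smooth data, so no uniform estimate for $\db$ is needed.

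Several ideas are borrowed. The operators are of Leibenzon's type, and they are an elementary version of the action of microdifferential operators on holomorphic functions (cf. \cite{BS}). Their estimate uses the gain in complex tangential directions noted by Stein \cite{St}. The symbols live near Webster's lift of the boundary \cite{W}, and we extend them almost holomorphically as in H\"ormander--Wermer \cite{HW}. To find them we adapt Kohn's method of weights \cite{K1} in $\C^2$, and we use his multiplier ideals \cite{K2} in $\C^n$.

\medskip

We now state the result. Kohn's notion of finite ideal type is recalled in Section \ref{high}.

\begin{thm}\label{main}
Let $\Omega\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with $C^\infty$ boundary, and let $p\in\Omega$. Assume that either
\begin{itemize}
\item[(i)] $n=2$, or
\item[(ii)] some complex hyperplane through $p$ meets $\partial\Omega$ only at points of finite ideal type.
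\end{itemize}
Then there are bounded linear operators $\G_1,\dots,\G_n$ on $H^\infty(\Omega)$ such that
$$f-f(p)=\sum_{j=1}^n(z_j-p_j)\,\G_jf,\qquad f\in H^\infty(\Omega).$$
Moreover, there are $c_j\in C(\Ob)$ such that $\G_jf-c_jf$ extends continuously to $\Ob$ for every $f\in H^\infty(\Omega)$. In particular, each $\G_j$ preserves $A(\Omega)$.
\end{thm}

By Kohn \cite{K2} and Diederich--Forn{\ae}ss \cite{DF}, every boundary point of a bounded pseudoconvex domain with real-analytic boundary is of finite ideal type. This gives the following answer to Gleason's question.

\begin{cor}
Let $\Omega$ be a bounded pseudoconvex domain, either in $\C^2$ with $C^\infty$ boundary or in $\C^n$ with real-analytic boundary. For every $p\in\Omega$, the maximal ideals of $A(\Omega)$ and $H^\infty(\Omega)$ at $p$ are generated by the functions $z_j-p_j$.
\end{cor}

\section{Proof of the Theorem}

We take $p=0$, write $M=\partial\Omega$, and fix the integers
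$$m=n+1,\qquad N=2m+1.$$
The $L^2$ Sobolev space $W^m(\Omega)$ embeds in $C(\Ob)$.

Let $\rho$ be twice the signed distance to $M$, negative in $\Omega$. Choose $t_0>0$ so that $\{\operatorname{dist}(\cdot,M)<4t_0\}$ is a tubular neighborhood of $M$, and let $U=\{\operatorname{dist}(\cdot,M)<t_0\}$. On $U$ put
$$\rho_j=\frac{\partial\rho}{\partial z_j},\qquad \rho'=(\rho_1,\dots,\rho_n),\qquad \nu=\overline{\rho'},\qquad \ell(z,\xi)=\sum_{j=1}^n\nu_j(z)\xi_j.$$
Then $\nu$ is the outer unit normal and $\ell(z,\rho'(z))=1$. Set
$$\tM=\{(z,[\rho'(z)]):z\in M\}\subset\C^n\times\mathbb{P}^{n-1},$$
and let $d$ denote the distance to $\tM$. Functions of $(z,[\xi])$ are regarded as functions of $(z,\xi)$ that are homogeneous of degree zero in $\xi$. By Taylor's formula,
\begin{equation}\label{taylor}
v\in C^K,\quad v=O(d^K)\quad\Longrightarrow\quad D^\gamma v=O(d^{K-|\gamma|})\quad\text{for }|\gamma|\le K,
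\end{equation}
where $D^\gamma$ denotes real derivatives.

Finally, let $\A$ be the algebra of functions $a$, of class $C^{2N+1}$ in some neighborhood of $\tM$, such that
$$\db a=O(d^N).$$
Here $\db$ is taken in all the variables of $\C^n\times\mathbb{P}^{n-1}$. An element of $\A$ without zeros on $\tM$ is invertible in $\A$.

\subsection{The integral operators}

A {\it symbol of degree} $k\ge1$ is a homogeneous polynomial $P(z,\xi)=\sum_{|\alpha|=k}P_\alpha(z)\xi^\alpha$ whose coefficients are continuous and compactly supported in $U$. Fix $\chi\in C_c^\infty(-t_0,t_0)$ equal to $1$ near $0$. For $f\in H^\infty(\Omega)$ and $z\in\Omega\cap U$, define
\begin{equation}\label{op}
\T_Pf(z)=\int_0^{t_0}\chi(t)\frac{t^{k-1}}{(k-1)!}\sum_{|\alpha|=k}P_\alpha(z)\,(\partial^\alpha f)(z-t\nu(z))\,dt,
\end{equation}
and put $\T_Pf=0$ on $\Omega\setminus U$. We write $\equiv$ between two expressions if their difference is a bounded linear operator from $H^\infty(\Omega)$ to $C^m(\Ob)$ applied to $f$.

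The segment of integration in \eqref{op} can approach $M$ only at its end $t=0$, and for $k\ge2$ the kernel vanishes there. This gives the following rules.

\begin{lem}\label{ibp}
Let $P$ be a symbol of degree $k$ with $C^{m+1}$ coefficients, and let $c\in C_c^{m+1}(U)$. Then
\begin{itemize}
\item[(a)] $\T_{\ell P}f\equiv\T_Pf$ and $\T_{c\ell^k}f\equiv cf$;
\item[(b)] $\partial_{\bar z_i}\T_Pf\equiv\T_Qf$, where $Q=\ell^{k+1}\partial_{\bar z_i}(P/\ell^k)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $F(z,t)$ be the sum over $\alpha$ in \eqref{op}. Since $f$ is holomorphic, the corresponding sum for $\ell P$ is $-\partial F/\partial t$. Integrating by parts, with no term at $t=0$, we get
$$\T_{\ell P}f=-\int_0^{t_0}\chi(t)\frac{t^k}{k!}\frac{\partial F}{\partial t}\,dt=\T_Pf+\int_0^{t_0}\chi'(t)\frac{t^k}{k!}F\,dt.$$
The last integral involves $f$ only on a fixed compact subset of $\Omega$. This proves the first relation in (a), for which $C^m$ coefficients suffice. The second follows from the first and
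$$\T_{c\ell}f=cf+c\int_0^{t_0}\chi'(t)f(z-t\nu)\,dt.$$

For holomorphic $h$ we have $\partial_{\bar z_i}[h(z-t\nu)]=-t\sum_j(\partial_{\bar z_i}\nu_j)(\partial_jh)(z-t\nu)$. Hence
$$\partial_{\bar z_i}\T_Pf=\T_{\partial_{\bar z_i}P}f-k\,\T_{P\partial_{\bar z_i}\ell}f.$$
Since $Q=\ell\,\partial_{\bar z_i}P-kP\,\partial_{\bar z_i}\ell$, (b) follows from (a).
\end{proof}

\begin{eg}
On the unit ball $\nu=z/|z|$. If $P_j=\xi_j/|z|$ near the sphere, then $P_j/\ell=\xi_j/\sum_iz_i\xi_i$ is holomorphic near $\tM$. Near the sphere, $\T_{P_j}f$ differs by a smooth function from Leibenzon's solution $\int_0^1(\partial_jf)(rz)\,dr$.
\end{eg}

We say that $P$ {\it vanishes to order} $K$ if its coefficients are of class $C^K$ and $P=O(d^K)$ for $|\xi|=1$.

\begin{lem}\label{est}
If $P$ vanishes to order $K=2j+1$, then $\T_P:H^\infty(\Omega)\to C^j(\Ob)$ is bounded.
\end{lem}

\begin{proof}
Let $z\in\Ob\cap U$ and $0<t<t_0$. The point $w=z-t\nu(z)$ has distance $s=t+\operatorname{dist}(z,M)$ from $M$. Choose unitary coordinates in which $\nu(z)=\rho'(z)=(0,\dots,0,1)$, and write $\xi=(\xi',\xi_n)$, $\alpha=(\alpha',\alpha_n)$. By the interior ball condition, $\Omega$ contains the polydisc with center $w$ and radii $c\sqrt s,\dots,c\sqrt s,cs$, where $c>0$ depends only on $\Omega$. Thus
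$$|\partial^\alpha f(w)|\le Cs^{-|\alpha|+|\alpha'|/2}\|f\|_\infty.$$
If $S(\xi)$ is a homogeneous polynomial with $|S(\xi',1)|\le B$ for $|\xi'|\le\sqrt s$, then its coefficient of $\xi^\alpha$ is bounded by $CBs^{-|\alpha'|/2}$. Therefore
\begin{equation}\label{cauchy}
|(S(\partial)f)(w)|\le CBs^{-\deg S}\|f\|_\infty.
\end{equation}

A derivative in $z$, of order at most $j$, of the integrand in \eqref{op} is a finite sum of bounded multiples of terms $t^{k-1}(S(\partial)f)(w)$, where
$$S(\xi)=\xi^\beta D_z^\gamma P(z,\xi),\qquad |\beta|+|\gamma|\le j.$$
We have $d(z,[\xi':1])\le C\sqrt s$ for $|\xi'|\le\sqrt s$. By \eqref{taylor}, we may take $B=Cs^{(K-|\gamma|)/2}$ in \eqref{cauchy}. Each term is then bounded by
$$Ct^{k-1}s^{K/2-j-k}\|f\|_\infty\le Ct^{-1/2}\|f\|_\infty.$$
For fixed $t>0$ these derivatives are continuous in $z\in\Ob$. The lemma follows by dominated convergence.
\end{proof}

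\subsection{Reduction to an equation for symbols}

We use Kohn's theorem \cite{K1}: on a smoothly bounded pseudoconvex domain, every $\db$-closed $(0,q)$-form with $W^m$ coefficients, $q\ge1$, equals $\db u$ for some $u$ with $W^m$ coefficients. The solution of least $W^m$ norm depends linearly and boundedly on the form. The next lemma is a standard consequence.

\begin{lem}\label{sob}
Every holomorphic $h\in W^m(\Omega)$ with $h(0)=0$ can be written as $\sum z_jh_j$, where the $h_j\in W^m(\Omega)$ are holomorphic and depend linearly and boundedly on $h$.
\end{lem}

\begin{proof}
Take generators $e_1,\dots,e_n$ that anticommute with each other and with the $d\bar z_j$. Let $\iota$ be the antiderivation with $\iota e_j=z_j$ that annihilates ordinary forms. Then $\iota^2=0$ and $\iota\db=-\db\iota$. Put $\sigma=\sum\bar z_je_j/|z|^2$, so that $\iota\sigma=1$.

Near $0$ write $h=\iota\gamma$ with $\gamma=\sum\gamma_je_j$ holomorphic. Let $\phi$ be a cutoff function with small support, equal to $1$ near $0$, and set
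$$v_1=\phi\gamma+(1-\phi)h\sigma,\qquad v_k=\sigma\wedge(\db\sigma)^{k-2}\wedge\db v_1\quad(k\ge2).$$
All these have $W^m$ coefficients, because $\db h=0$ and $\db v_1$ vanishes near $0$. They satisfy $\iota v_1=h$, $\iota v_{k+1}=\db v_k$ and $v_{n+1}=0$.

Starting from $w_{n+1}=w_{n+2}=0$, solve $\db w_k=v_k+\iota w_{k+1}$ in $W^m$ for $k=n,\dots,2$. This is possible since
$$\db(v_k+\iota w_{k+1})=\iota v_{k+1}-\iota(v_{k+1}+\iota w_{k+2})=0.$$
Then $\sum h_je_j=v_1+\iota w_2$ is holomorphic and is mapped to $h$ by $\iota$.
\end{proof}

\begin{pro}\label{crit}
Let $\Omega\subset\C^n$ be any smoothly bounded pseudoconvex domain containing $0$. Suppose that there are $a_1,\dots,a_n\in\A$ with
\begin{equation}\label{bez}
z_1a_1+\dots+z_na_n=1\quad\text{near }\tM.
\end{equation}
Then the conclusions of Theorem \ref{main} hold at $p=0$.
\end{pro}

\begin{proof}
Put $\eta=\xi/\ell(z,\xi)-\rho'(z)$. Near $\tM$ we have $a_j(z,\xi)=a_j(z,\rho'(z)+\eta)$, and $d$ is comparable to $|\rho|+|\eta|$. Let $\kappa\in C_c^\infty(U)$ be equal to $1$ near $M$ and supported sufficiently close to $M$. Define
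$$R_j=\sum_{|\alpha|\le N}\frac{1}{\alpha!}(\partial_\xi^\alpha a_j)(z,\rho'(z))\,\eta^\alpha,\qquad P_j=\kappa\,\ell^NR_j.$$
As $\ell\eta$ is linear in $\xi$, each $P_j$ is a symbol of degree $N$ with $C^{N+1}$ coefficients. Differentiating \eqref{bez} in $\xi$ gives
\begin{equation}\label{sum}
\sum_jz_jP_j=\kappa\,\ell^N.
\end{equation}

Expand $a_j(z,\rho'(z)+\eta)$ in $\eta,\bar\eta$ up to order $N$. The terms free of $\bar\eta$ add up to $R_j$. In any other term, say of total degree $i$, the coefficient is a constant times a derivative of order $i-1$ of a component of $\db a_j$ at $(z,\rho'(z))$. It is $O(|\rho|^{N-i+1})$ by \eqref{taylor}. Hence $a_j-R_j=O(d^{N+1})$, and \eqref{taylor} gives $\db R_j=O(d^N)$.

Consequently the symbols $\ell^{N+1}\partial_{\bar z_i}(P_j/\ell^N)$ vanish to order $N=2m+1$. By Lemmas \ref{ibp}(b) and \ref{est},
$$\|\db\T_{P_j}f\|_{C^m(\Ob)}\le C\|f\|_\infty.$$
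Kohn's theorem gives $u_j\in W^m(\Omega)$, linear and bounded in $f$, such that $\T_{P_j}f-u_j$ is holomorphic. By \eqref{sum},
\begin{align*}
h&:=f-f(0)-\sum_jz_j(\T_{P_j}f-u_j)\\
&\phantom{:}=(1-\kappa)f-f(0)+(\kappa f-\T_{\kappa\ell^N}f)+\sum_jz_ju_j.
\end{align*}
The first line shows that $h$ is holomorphic and $h(0)=0$. The second line and Lemma \ref{ibp}(a) show that $\|h\|_{W^m}\le C\|f\|_\infty$. With $h_j$ from Lemma \ref{sob}, the holomorphic functions
$$\G_jf=\T_{P_j}f-u_j+h_j$$
satisfy $\sum z_j\G_jf=f-f(0)$.

Finally, let $c_j(z)=\kappa(z)a_j(z,\rho'(z))$. The symbol $P_j-c_j\ell^N$ vanishes to order $1$. By Lemmas \ref{ibp}(a) and \ref{est}, $f\mapsto\T_{P_j}f-c_jf$ is bounded from $H^\infty(\Omega)$ to $C(\Ob)$. Since $W^m(\Omega)\subset C(\Ob)$, so is $f\mapsto\G_jf-c_jf$.
\end{proof}

It remains to solve \eqref{bez}. By Hartogs' theorem there is no holomorphic solution depending on $z$ alone, which is the reason for introducing $\xi$.

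\subsection{Two dimensional case}

Let $n=2$. On $U$ consider
$$L=L_1\partial_1+L_2\partial_2=\rho_2\partial_1-\rho_1\partial_2,\qquad \n=\nu_1\partial_1+\nu_2\partial_2,\qquad \lambda=\sum_{j,k}\rho_{j\bar k}L_j\bar L_k.$$
The fields $L,\n$ form a frame of $(1,0)$-vectors with $L\rho=0$ and $\n\rho=1$, and $\lambda$ is the Levi form. Since $L$ is divergence free and $|\nabla\rho|$ is constant, the adjoint of $\bar L$ in $L^2(M)$ is $-L$.

We first solve the tangential Cauchy--Riemann equation modulo a high power of $\lambda$. No compatibility condition on the data is needed.

\begin{pro}\label{solve}
Let $k,r\ge1$ be integers and let $\beta\in C^\infty(M)$. There are $u,b\in C^r(M)$ such that $\bar Lu=\beta+\lambda^kb$.
\end{pro}

\begin{proof}
Let $\Lambda=(1+\Delta_M)^{1/2}$, where $\Delta_M\ge0$ is the Laplace--Beltrami operator, and let $\|v\|_s=\|\Lambda^sv\|_{L^2(M)}$. We claim that for every real $s$,
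\begin{equation}\label{apriori}
\|v\|_s\le C\big(\|\bar Lv\|_s+\|\lambda^kv\|_{s+k}\big),\qquad v\in C^\infty(M).
\end{equation}
Granting this, the Hahn--Banach theorem gives $u\in W^{-s}(M)$ and $b\in W^{-s-k}(M)$ with
$$\int_M\beta v=-\int_Mu\,\bar Lv-\int_Mb\,\lambda^kv$$
for all smooth $v$. This means $\bar Lu=\beta+\lambda^kb$, and $u,b\in C^r(M)$ if $-s$ is large. We prove \eqref{apriori} in three steps.

\smallskip

{\it Step 1: a weighted estimate.} Let $\psi=|z|^2$ and $t\ge1$. Put
$$D=e^{t\psi}\bar Le^{-t\psi}=\bar L-t\bar L\psi,\qquad D^*=-L-tL\psi.$$
With $Z=\sum_j(\bar LL_j)\partial_j$ we have $[L,\bar L]=\bar Z-Z$ and $\bar LL\psi=1+Z\psi$. Hence
$$[D,D^*]=-2t+(\bar Z-t\bar Z\psi)-(Z+tZ\psi).$$
Applying $\bar L$ to $L\rho=0$ gives $Z\rho=-\lambda$, so $Z=gL-\lambda\n$ with $g$ smooth. Therefore
$$[D,D^*]=-2t+\bar gD+gD^*+\lambda(X+tc),$$
where $X=\n-\bar\n$ is tangent to $M$ and $c=(\n+\bar\n)\psi$. For $w\in C^\infty(M)$ it follows that
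$$2t\|w\|_0^2+\|D^*w\|_0^2=\|Dw\|_0^2+(\bar gDw+gD^*w,w)+((X+tc)w,\lambda w).$$
The last term is bounded by $C(\|w\|_0+t\|w\|_{-1})\|\lambda w\|_1$. Absorbing $D^*w$ into the left side, we obtain
$$\sqrt t\,\|w\|_0\le C\big(\|Dw\|_0+\|w\|_0+\|\lambda w\|_1+t\|w\|_{-1}\big).$$
Take $w=\Lambda^sv$. The commutator of $\Lambda^s$ with $\bar L$ has order $s$, and its commutator with a smooth function has order $s-1$. Thus
\begin{equation}\label{weight}
\sqrt t\,\|v\|_s\le C\big(\|Dv\|_s+\|v\|_s+\|\lambda v\|_{s+1}+t\|v\|_{s-1}\big),
\end{equation}
with $C$ independent of $t$.

\smallskip

{\it Step 2: higher powers of $\lambda$.} Put $x_j=\|\lambda^jv\|_{s+j}$. For $1\le j<k$,
\begin{align*}
x_j^2&=(\Lambda^{2s+2j}\lambda^{j+1}v,\lambda^{j-1}v)+([\lambda,\Lambda^{2s+2j}]\lambda^jv,\lambda^{j-1}v)\\
&\le x_{j+1}x_{j-1}+C_0x_jx_{j-1}.
\end{align*}
So $x_{j+1}/x_j\ge x_j/x_{j-1}-C_0$ whenever $x_j\neq0$. If $x_1>(1+kC_0)x_0$, then all these ratios are at least $1$, and $x_1\le x_k$. In every case $x_1\le(1+kC_0)x_0+x_k$.

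Insert this in \eqref{weight} and fix $t$ so large that $\|v\|_s$ can be absorbed. Replacing $v$ by $e^{t\psi}v$, we get
\begin{equation}\label{compact}
\|v\|_s\le C\big(\|\bar Lv\|_s+\|\lambda^kv\|_{s+k}+\|v\|_{s-1}\big).
\end{equation}

\smallskip

{\it Step 3: removal of the last term.} Let $E$ be the space of all limits in $W^s(M)$ of smooth functions $v_i$ with $\|\bar Lv_i\|_s+\|\lambda^kv_i\|_{s+k}\to0$. By \eqref{compact} and Rellich's lemma, $E$ is finite dimensional. It is invariant under multiplication by $z_1$ and $z_2$, since these commute with $\bar L$.

If $E\neq0$, the two multiplications have a common eigenvector $v$. Then $v$ is a nonzero distribution supported at one point, and $\bar Lv=0$. This is impossible, because a nonvanishing vector field raises the order of such a distribution by exactly one. Hence $E=0$.

If \eqref{apriori} were false, there would be a sequence $v_i$ as above with $\|v_i\|_s=1$. A subsequence would converge in $W^{s-1}$, and then in $W^s$ by \eqref{compact}, to a nonzero element of $E$. This proves \eqref{apriori}.
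\end{proof}

Next we lift such solutions to symbols. We identify $M$ with $\tM$ and take $r=4N+1$.

\begin{lem}\label{lift}
If $b_0\in C^r(M)$ and $\bar Lb_0\in\lambda^{2N}C^r(M)$, then $b_0$ is the restriction to $\tM$ of an element of $\A$.
\end{lem}

\begin{proof}
The fields $\bar L$ and $\bar\n$ will act in $z$, with $\xi$ fixed. Let $\tau=(\rho_2\xi_1-\rho_1\xi_2)/\ell$. This function is holomorphic in $\xi$, vanishes on $\tM$, and satisfies $\xi/\ell=\rho'+\tau(\nu_2,-\nu_1)$. Using this identity and $\rho_1\bar L\rho_2-\rho_2\bar L\rho_1=-\lambda$, we find
$$\bar L\tau=-\lambda+g_1\tau+g_2\tau^2,$$
where $g_1,g_2$ are smooth functions of $z$.

Put $b_{-1}=0$, and choose $b_1,\dots,b_N$ on $M$ successively so that
\begin{equation}\label{rec}
(j+1)\lambda b_{j+1}=\bar Lb_j+jg_1b_j+(j-1)g_2b_{j-1},\qquad 0\le j<N.
\end{equation}
The function $b_0$ enters only through $\bar Lb_0$. By induction we can therefore take $b_j\in\lambda^{2N+1-2j}C^{r-j}(M)$ for $1\le j\le N$. Extend the $b_j$ constantly along the normals, and let $B=\sum_{j=0}^Nb_j\tau^j$. By \eqref{rec}, $\bar LB=O(|\tau|^N)$ on $\{\rho=0\}$. Define
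$$a=\sum_{i=0}^N\frac{(-\rho)^i}{i!}\,\bar\n^iB.$$
Then $a$ is of class $C^{2N+1}$, is holomorphic in $\xi$, and equals $b_0$ on $\tM$. Since $\bar\n\rho=1$,
$$\bar\n a=\frac{(-\rho)^N}{N!}\,\bar\n^{N+1}B=O(d^N).$$

It remains to show that $e=\bar La$ is $O(d^N)$. The $(0,1)$-field $[\bar\n,\bar L]$ annihilates $\rho$, so it equals $g_3\bar L$ for a smooth $g_3$. Hence
$$\bar\n e=g_3e+O(|\rho|^N),\qquad e=O(|\tau|^N)\ \text{ on }\{\rho=0\}.$$
Take real coordinates centered at a point $x_0\in\tM$, one of which is $\rho$. Suppose that the lowest nonzero homogeneous term $e_j$ in the Taylor expansion of $e$ has degree $j<N$. By the second relation $e_j=\rho^iq$, where $i\ge1$ and the polynomial $q$ is not divisible by $\rho$. By the first relation, the constant field $\bar\n(x_0)$ annihilates $e_j$. But
$$\bar\n(x_0)e_j=\rho^{i-1}\big(iq+\rho\,\bar\n(x_0)q\big)\neq0.$$
So all derivatives of $e$ of order less than $N$ vanish on $\tM$, as required.
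\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (i)]
Let $\sigma_j=\bar z_j/|z|^2$ on $M$. Since $z_1\bar L\sigma_1+z_2\bar L\sigma_2=0$, there is $\beta\in C^\infty(M)$ with $\bar L\sigma_1=-z_2\beta$ and $\bar L\sigma_2=z_1\beta$. Take $u,b$ from Proposition \ref{solve} with $k=2N$. Then
$$\bar L(\sigma_1+z_2u)=z_2\lambda^{2N}b,\qquad \bar L(\sigma_2-z_1u)=-z_1\lambda^{2N}b.$$
By Lemma \ref{lift}, the functions $\sigma_1+z_2u$ and $\sigma_2-z_1u$ extend to $a_1',a_2'\in\A$. The element $z_1a_1'+z_2a_2'$ equals $1$ on $\tM$, so it is invertible in $\A$. Thus $a_j=a_j'/(z_1a_1'+z_2a_2')$ solves \eqref{bez}, and Proposition \ref{crit} applies.
\end{proof}

\subsection{High dimensional case}\label{high}

Let $z_0\in M$. Following \cite{K2}, let $\mathcal I$ be the smallest ideal of germs of smooth complex valued functions at $z_0$ with these properties:
\begin{itemize}
\item[(K1)] $\rho\in\mathcal I$;
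\item[(K2)] if $f\in\mathcal I$ and $|g|^k\le|f|$ for some $k$, then $g\in\mathcal I$;
\item[(K3)] if $0\le j\le n-1$ and $f_1,\dots,f_j\in\mathcal I$, then $\mathcal I$ contains the coefficient of
$$\partial f_1\wedge\dots\wedge\partial f_j\wedge\partial\rho\wedge\db\rho\wedge(\partial\db\rho)^{n-1-j}.$$
\end{itemize}
The point $z_0$ is of {\it finite ideal type} if $1\in\mathcal I$. At such points $\A$ contains cutoff functions.

\begin{pro}\label{cut}
Let $z_0$ be of finite ideal type, let $x_0\in\tM$ lie over $z_0$, and let $V$ be a neighborhood of $x_0$. There is $\phi\in\A$, compactly supported in $V$, with $\phi=1$ near $x_0$.
\end{pro}

\begin{proof}
We may assume $\rho_n(z_0)\neq0$. We work in the chart $\xi_n=1$, with holomorphic coordinates $x=(z,\xi_1,\dots,\xi_{n-1})$. Put $\theta_i=\rho_i/\rho_n$, $y_i=\xi_i-\theta_i$, and
$$G_0=(\rho,y_1,\dots,y_{n-1},\bar y_1,\dots,\bar y_{n-1}).$$
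Then $|G_0|$ is comparable to $d$ near $x_0$. A {\it chain} is a finite list of smooth germs at $x_0$ obtained from $G_0$ by appending germs one at a time. A germ $g$ may be appended to a list $G$ if
\begin{itemize}
\item[(a)] $|g|^l\le C|G|$ for some integer $l\ge1$ and some $C$, or
\item[(b)] $g=\det(\partial F_i/\partial\bar x_j)$ for some entries $F_1,\dots,F_{2n-1}$ of $G$.
\end{itemize}

\smallskip

{\it Step 1: some chain contains $1$.} Chains can be concatenated. So the germs that occur in chains form an ideal $J$, which is closed under conjugation and under (a) and (b). The elements of $J$ that depend only on $z$ form an ideal satisfying (K1) and (K2).

To check (K3), let $\vartheta=dz_n+\sum_{i<n}\theta_idz_i$ and $q=n-1-j$. Then
$$\partial\rho\wedge(\db\partial\rho)^q=\rho_n^{q+1}\,\vartheta\wedge\Big(\sum_{i<n}\db\theta_i\wedge dz_i\Big)^q.$$
Hence the conjugate of the coefficient in (K3) is a smooth linear combination of the coefficients of the forms
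$$\db\bar f_1\wedge\dots\wedge\db\bar f_j\wedge\db\rho\wedge\db\theta_{i_1}\wedge\dots\wedge\db\theta_{i_q}.$$
Up to sign, such a coefficient is the determinant (b) of the functions
$$\bar f_1,\dots,\bar f_j,\ \rho,\ y_{i_1},\dots,y_{i_q},\ \bar y_1,\dots,\bar y_{n-1}.$$
So (K3) holds, and $1\in\mathcal I\subset J$.

\smallskip

{\it Step 2: descent along the chain.} Fix a chain containing $1$. Shrink $V$ so that all its entries are defined, and all its relations hold, near the compact set $\overline V$. Call a list $G$ {\it good} if for every $k\ge1$ there is $\phi\in C_c^{k+1}(V)$, equal to $1$ near $x_0$, with
\begin{equation}\label{good}
|D^\gamma\db\phi|\le C|G|^k,\qquad|\gamma|\le k.
\end{equation}
The full chain is good, since it contains $1$. We show that if $(G,g)$ is an initial part of the chain and is good, then $G$ is good. It follows that $G_0$ is good, and taking $k=2N$ proves the proposition.

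In case (a), it suffices to use \eqref{good} for $(G,g)$ with $lk$ in place of $k$.

In case (b), let $\phi$ satisfy \eqref{good} for $(G,g)$ with an exponent $k'\ge3k+1$ to be chosen. On $\{g\ne0\}$, let $Y_1,\dots,Y_{2n-1}$ be the $(0,1)$-fields with $Y_iF_j=\delta_{ij}$. Their coefficients are smooth functions divided by $g$. They commute, because their brackets are $(0,1)$-fields annihilating every $F_j$. Put
$$w=\sum_{1\le|\alpha|\le2k}\frac{(-F)^\alpha}{\alpha!}Y^\alpha\phi.$$
The sum for $Y_i(\phi+w)$ telescopes, so
\begin{equation}\label{tel}
\db(\phi+w)=\sum_i\sum_{|\alpha|=2k}\frac{(-F)^\alpha}{\alpha!}(Y^\alpha Y_i\phi)\,\db F_i.
\end{equation}

Let $\zeta=\zeta_0(|G|^2/|g|^2)$, where $\zeta_0\in C_c^\infty(-4,4)$ equals $1$ on $[0,1]$. On the set $\{|G|<2|g|\}$, the derivatives of $\db\phi$ up to order $k'$ are $O(|g|^{k'})$. Hence, on this set, the derivatives up to order $k+1$ of $\zeta w$, and of $Y^\alpha\phi$ for $1\le|\alpha|\le2k+1$, are $O(|g|^{k'-c_k})$. Here $c_k$ does not depend on $k'$, and we choose $k'\ge c_k+k+2$.

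Then $\zeta w$ extends by zero across $\{g=0\}$ to a $C^{k+1}$ function, whose derivatives up to order $k+1$ are $O(|g|^{k+2})$. It vanishes wherever $\phi$ is locally constant. So $\tilde\phi=\phi+\zeta w$ belongs to $C_c^{k+1}(V)$ and equals $1$ near $x_0$.

Where $|G|\ge|g|$, both $\phi$ and $\zeta w$ satisfy \eqref{good}. On the open set $\{|G|<|g|\}$ we have $\zeta=1$, and \eqref{good} for $\tilde\phi$ follows from \eqref{tel}, since $|F|\le C|G|$. Thus $G$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in case (ii)]
After a linear change of coordinates, the hyperplane is $\{z_1=0\}$. By Proposition \ref{cut} and compactness, there are $\phi_1,\dots,\phi_q\in\A$ with two properties: near each point of $\tM\cap\{z_1=0\}$ one of them equals $1$, and on the support of each $\phi_i$ some coordinate $z_{j(i)}$, $j(i)\ge2$, has no zeros. Put
$$\psi_0=\prod_{l=1}^q(1-\phi_l),\qquad\psi_i=\phi_i\prod_{l<i}(1-\phi_l)\quad(1\le i\le q).$$
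These functions belong to $\A$ and add up to $1$, and $\psi_0$ vanishes near $\tM\cap\{z_1=0\}$. Hence
$$a_1=\frac{\psi_0}{z_1},\qquad a_j=\sum_{i:\,j(i)=j}\frac{\psi_i}{z_j}\quad(2\le j\le n)$$
belong to $\A$ and solve \eqref{bez}. Proposition \ref{crit} completes the proof.
\end{proof}

\begin{rem}
We have not settled the Gleason problem for arbitrary smoothly bounded pseudoconvex domains in $\C^n$, $n\ge3$. Proposition \ref{crit} holds for all of them, so it would suffice to solve \eqref{bez}. For $n=2$ this led to a single equation of top degree on $M$. For $n\ge3$ it leads to an overdetermined system, and we do not know whether that system is always solvable.
\end{rem}

\end{document}
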